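\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Situation}[Theorem]{Situation}
\newtheorem{Construction}[Theorem]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\ev}{\mathrm{ev}}
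\newcommand{\pr}{\mathrm{pr}}

\title{Witt vectors, ramified degenerations and the Tsen--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Tsen--Lang theorem for function fields over finite fields survives every degeneration from characteristic zero over a regular base, with no condition on ramification. As a consequence, we obtain a $C_i$ transfer principle for tame valued fields of mixed characteristic, and sharp bounds for the number of variables needed to solve forms over such fields.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we find rational points on mixed characteristic degenerations of complete intersections of low degree. By the theorems of Chevalley--Warning, Tsen \cite{Tsen} and Lang \cite{Lang}, forms of degrees $d_1,\dots,d_r$ in more than $\sum d_j^i$ variables have a common non-trivial zero over a field $k$ of transcendence degree $i-1$ over $\mbF_p$. One expects that every proper $k$-scheme which is a specialization of such a zero locus also has a $k$-point, although it is in general no longer defined by equations of low degree. For finite fields, this is known by the work of Fakhruddin--Rajan \cite{FR}, Esnault \cite{Esnault06} and Esnault--Xu \cite{EX}. Degenerations over function fields were studied by Starr--Xu \cite{SX} and Starr \cite{Starr}, under the assumption that all the ramification of the base comes from a local field of constants. As far as we know, the general case has been open even for $k=\mbF_p(t)$. We settle it in every transcendence degree. We then deduce a mixed characteristic counterpart of the transfer principle of Gambardella--Kartas \cite{GK} for tame valued fields.

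\subsection{Main results and outline of the method}

We fix a prime $p$. For forms $f=(f_1,\dots,f_r)$ in $n$ variables, of degrees $d_j\geq 1$, we write $Z(f)\subset\mbP^{n-1}$ for their zero scheme. We say that $f$ has \textit{level $i$} if $n>\sum_j d_j^i$. A scheme over a field has \textit{level $i$} if it receives a morphism from $Z(f)$ for some system $f$ of level $i$ over that field. A field is $T_i$ if every system of level $i$ has a non-trivial zero in it. The case $r=1$ of this condition is Lang's property $C_i$.

\begin{Definition}
For $i\geq 2$, let $\mcT_i$ be the class of fields of characteristic $p$ which are elementarily equivalent either to a field of transcendence degree at most $i-1$ over $\mbF_p$, or to an algebraic extension of $\mbF_p(x_1,\dots,x_{i-2})((t))$.
\end{Definition}

Thus $\mcT_2$ contains all global and local fields of characteristic $p$. Our main result is as follows.

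\begin{Theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $R$ be a regular local ring of characteristic zero whose residue field $k$ belongs to $\mcT_i$. Let $\mcX$ be a proper $R$-scheme whose generic fiber has level $i$. Then $\mcX(k)\neq\emptyset$.
\end{Theorem}

To see the difficulty, let $R$ be a discrete valuation ring with residue field $\mbF_p(t)$. Suppose first that $R$ is \textit{prime regular}, which means that it contains a discrete valuation ring with finite residue field and the same uniformizer. Then one can run Tsen's argument over this ring of constants and apply the finite field case. This is not possible for
\[
R=\mbZ_p[t]_{(p)}[\varpi]/(\varpi^e-tp),\qquad e\geq 2.
\]
Indeed, no extension of this ring with the same residue field is prime regular, since otherwise a constant multiple of $t$ would be an $e$-th power in $\mbF_p(t)$.

We use constants of characteristic $p$ instead. One can always choose a uniformizer $s$ of $R$ such that the unit $u=p/s^e$ has transcendental residue. We regard $s$ as the Teichm\"uller lift of an element of a perfect valued field $F$. Polynomials in $u$ then become Witt vectors over $F$, and the degree in $u$ becomes the number of $p$-adic digits. Carries raise the degrees of the resulting equations far beyond the range of the Chevalley--Warning theorem. The following substitute shows that they do no harm. Here
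\[
v_e\Big(\sum_{a\geq0}[x_a]p^a\Big)=\min_a\,(v(x_a)+ea)
\]
is the Gauss valuation, and the valuation of a vector is the minimum over its entries.

\begin{Theorem}[Theorem \ref{thm:CW}]\label{intro:CW}
Let $g_1,\dots,g_r$ be forms over $\mbZ_p[s]$ of degrees $d_j$ in $n$ variables. Let $e,m,N_1,\dots,N_r$ be positive integers with $nm>\sum_j d_jN_j$. Then there exist a complete perfect real-valued field $F\supset\mbF_p(s)$ with $v(s)=1$ and a vector $x\in W(\mcO_F)^n$ such that
\[
v_e(x)=em,\qquad g_j(x)\equiv 0 \bmod p^{N_j}\quad(1\leq j\leq r),
\]
and the residue field of $F$ carries a valuation with residue field $\mbF_p$.
\end{Theorem}

The last condition is what keeps the residue field from growing. To obtain it, we consider the space of polynomial curves in the scheme of solutions. It is cut out by few equations, so that it has almost no cohomology in a large range of degrees. Evaluating the curves at a moving point shows that, apart from a single eigenvalue $1$, Frobenius acts on the relevant cohomology of the scheme of solutions with eigenvalues divisible by $p$. The trace formula then gives an $\mbF_p$-point on every compactification. This argument sees the number of equations but not their degrees in the digits.

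\subsection{Applications}

A henselian valued field of residue characteristic $p$ is \textit{tame} if it is defectless, its residue field is perfect and its value group is $p$-divisible.

\begin{Theorem}[Transfer principle, Theorem \ref{thm:transfer}]\label{intro:transfer}
Let $K$ be a tame field of characteristic zero with divisible value group. If its residue field belongs to $\mcT_i$, then $K$ is $T_i$, and in particular $C_i$.
\end{Theorem}

For real valuations, the value group need not be divisible.

\begin{Theorem}[Theorem \ref{thm:rankone}]
Let $K$ be a tame field of characteristic zero with value group $\Gamma\subset\mbR$ and residue field $k$ of transcendence degree $a$ over $\mbF_p$. Put $\rho=\sup_\ell\dim_{\mbF_\ell}\Gamma/\ell\Gamma$, where $\ell$ runs over the primes, and assume that $1\leq a+\rho<\infty$. Then $K$ is $C_{a+\rho+1}$. If $k$ is the perfection of $\mbF_p(x_1,\dots,x_a)$, then $K$ is not $C_{a+\rho}$.
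\end{Theorem}

Through close local fields, Theorem \ref{intro:main} also gives a lifting property modulo a fixed power of the uniformizer over all sufficiently ramified $p$-adic fields with a given residue field; see Corollary \ref{cor:close}.

\subsection{Earlier work and remaining questions}

Starr--Xu \cite{SX} treat degenerations of rationally simply connected varieties over a global function field, the base being a curve over a discrete valuation ring with finite residue field. Starr \cite[Theorem 3.10]{Starr} treats separably rationally connected varieties over prime regular rings whose residue field is the function field of a curve over an algebraically closed field. Their varieties are more general than ours, while their bases are more special.

The closest result to Theorem \ref{intro:transfer} in mixed characteristic is due to Kartas \cite{Kartas}. His argument gives the $C_2$ property in a fixed degree $d$ for tame fields containing a sufficiently large finite extension of $\mbQ_p$, depending on $d$. Theorem \ref{intro:transfer} needs no such subfield and applies in all degrees. It does not follow from \cite{GK}, which concerns equal characteristic: in mixed characteristic, the residue field and the value group do not determine the theory of a tame field.

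Counting Witt components goes back to Lang \cite{Lang}. Finding rational points from the divisibility of Frobenius eigenvalues is Esnault's method \cite{Esnault03}, and the acyclicity of spaces of rational maps is familiar from the work of Gaitsgory \cite{Gaitsgory}. The use of Kuhlmann's theorems \cite{Kuhlmann} to pass between degenerations and tame fields follows Kartas \cite{KartasC1,Kartas}. The coarsening used in Theorem \ref{thm:rankone} is that of Jahnke--Kartas \cite{JK}.

We do not prove Theorem \ref{intro:transfer} for an arbitrary $C_i$ residue field. Nor do we prove that Artin's conjecture holds in a fixed degree over all sufficiently ramified $p$-adic fields; Corollary \ref{cor:close} gives only approximate solutions.

\subsection{Organization of the article}

Section \ref{sec:val} collects three facts about valuations, and Section \ref{sec:coh} contains two cohomological lemmas. Theorem \ref{intro:CW} is proved in Section \ref{sec:CW}. We apply it to degenerations in Section \ref{sec:deg}, and we turn to tame fields in Section \ref{sec:tame}.

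\section{Constructions of valuations}\label{sec:val}

In this section, we record the constructions of valued fields that will be used later. In each case the point is to control the residue field.

\subsection{Composita and Gauss valuations}

\begin{Lemma}\label{lem:tensor}
Let $E$ be a field which is complete for a discrete or trivial valuation. Let $K$ and $L$ be valued extensions of $E$, where $K$ has the same value group as $E$. Denote the residue fields by $k_E,k_K,k_L$, and assume that $k_K\otimes_{k_E}k_L$ is a domain. Then $K\otimes_EL$ is a domain, and its fraction field has a valuation extending those of $K$ and $L$, with residue field $\Frac(k_K\otimes_{k_E}k_L)$. If $w_1,\dots,w_h\in\mcO_K$ have linearly independent residues over $k_E$, then $v(\sum w_l\otimes c_l)=\min_l v(c_l)$.
\end{Lemma}

\begin{proof}
Let $H\subset K$ be a finite-dimensional $E$-subspace. Since $E$ is complete, $H\cap\mcO_K$ is a finite free $\mcO_E$-module. Since the value groups agree, the residues of a basis are linearly independent over $k_E$. Hence every non-zero $z\in K\otimes_EL$ can be written as $cz_0$, where $c\in L^\times$ and $z_0\in\mcO_K\otimes_{\mcO_E}\mcO_L$ has non-zero image in $k_K\otimes_{k_E}k_L$. The value $v(z):=v(c)$ does not depend on this expression and satisfies the ultrametric inequality. It is additive on products because $k_K\otimes_{k_E}k_L$ is a domain. All the assertions follow.
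\end{proof}

Let $F$ be a complete perfect real-valued field of characteristic $p$ with residue field $\kappa$. Let $s\in F$ satisfy $v(s)=1$, and let $e\geq1$ be an integer. The function $v_e$ is a valuation on $W(\mcO_F)$ by \cite[\S1.4]{FF}. We denote by $L_{F,e}$ the completion of $\Frac W(\mcO_F)$ for $v_e$.

\begin{Lemma}\label{lem:gauss}
The residue field of $L_{F,e}$ is the rational function field $\kappa(\bar u)$, where $u=p/[s]^e$.
\end{Lemma}

\begin{proof}
The Teichm\"uller map is additive modulo $p$, so it embeds $\kappa$ into the residue field. Let $x=\sum[x_a]p^a=\sum[x_as^{ea}]u^a$ be non-zero, and choose $c\in F$ with $v(c)=v_e(x)$. Then $x/[c]$ is congruent modulo the maximal ideal to a polynomial in $u$ with integral Teichm\"uller coefficients. Thus $\kappa$ and $\bar u$ generate the residue field. If $c_0,\dots,c_h\in\mcO_F$ are not all in the maximal ideal, then $v_e(\sum_a[c_as^{e(h-a)}]p^a)=eh$, so that $\sum[c_a]u^a$ is a unit. Thus $\bar u$ is transcendental over $\kappa$.
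\end{proof}

\subsection{Valuations from blow-ups}

Let $S$ be a quasi-compact and quasi-separated scheme with an effective Cartier divisor $D$. A blow-up $S'\to S$ is \textit{admissible} if its center is defined by an ideal of finite type containing $\mcO_S(-bD)$ for some $b$. Admissible blow-ups form a cofiltered system and are stable under composition \cite[Tag 080L]{Stacks}. The following lemma is standard in the theory of Riemann--Zariski spaces (cf.\ \cite{Temkin}).

\begin{Lemma}\label{lem:RZ}
Let $(z_{S'})$ be a compatible system of points of the admissible blow-ups. Then there exist a valuation ring $\mcO$ with residue field $\varinjlim\kappa(z_{S'})$ and compatible morphisms $\Spec\mcO\to S'$ which send the closed point to $z_{S'}$ and the generic point into $S\setminus D$.
\end{Lemma}

\begin{proof}
Let $A=\varinjlim\mcO_{S',z_{S'}}$, and let $h\in A$ be an equation of $D$. It is a non-zero-divisor at each stage, so it is not nilpotent. Let $\mathfrak p$ be maximal among the primes of $A$ not containing $h$. We show that $\mcO=A/\mathfrak p$ is a valuation ring.

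Let $x,y\in A\setminus\mathfrak p$. By maximality, $h^b\in(x,c)$ for some $b\geq1$ and $c\in\mathfrak p$. The ideal $(x,y,c)$ therefore comes from the center of an admissible blow-up of some $S'$, so it is principal. As $A$ is local, it is generated by one of $x,y,c$. It is not generated by $c$, since it contains $h^b$. Hence one of $x,y$ divides the other.
\end{proof}

\section{Cohomology of punctured tubes}\label{sec:coh}

In this section, schemes are separated and of finite type over $\mbF_p$. We fix a prime $\ell\neq p$. Cohomology is taken after base change to $\overline{\mbF}_p$, and ``eigenvalue'' means eigenvalue of the geometric Frobenius.

\subsection{Cones defined by few equations}

\begin{Definition}
A \textit{triple} $(A,Z,O)$ consists of a scheme $A$ over $\mbA^1=\Spec\mbF_p[s]$, with fiber $A_0$ over $s=0$, a closed subset $Z\subset A\setminus A_0$, and an open subset $O\subset A_0$. Writing $j\colon Z\to A$ for the inclusion, we put
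\[
\Psi_Z=(Rj_*\mbQ_\ell)|_{A_0},\qquad H^l(O;Z)=H^l(O,\Psi_Z).
\]
A \textit{morphism} $(A',Z',O')\to(A,Z,O)$ is an $\mbA^1$-morphism from the perfection of $A'$ to that of $A$ which maps $Z'$ into $Z$ and $O'$ into $O$.
\end{Definition}

Perfection does not change the \'etale site. A morphism of triples therefore induces a pullback map $H^l(O;Z)\to H^l(O';Z')$. These maps are functorial, commute with Frobenius and preserve the unit class $1\in H^0$.

\begin{Lemma}\label{lem:cone}
Let $V$ be an affine space and $T\subset V$ a linear subspace of codimension $c$. Let $Z\subset\mbG_m\times V$ be the common zero set of $\nu$ functions. Assume that $Z$ contains $\mbG_m\times\{0\}$ and is stable under the scalar action on $V$. Then, for the triple $(\mbA^1\times V,Z,V\setminus T)$ and for $l<c-\nu-1$, we have
\[
H^l(V\setminus T;Z)=\begin{cases}\mbQ_\ell\cdot1\neq0&\text{if }l=0,\\ \mbQ_\ell(-1)&\text{if }l=1,\\0&\text{if }l\geq2.\end{cases}
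\]
\end{Lemma}

\begin{proof}
We recall the contraction lemma \cite[Lemme 6.1]{Verdier}. Let $\pi$ be the projection of a vector bundle, with zero section $\sigma$. Let $\mcG$ be a constructible complex on the total space which, away from the zero section, is pulled back from the projectivization. Then $R\pi_*\mcG\simeq\sigma^*\mcG$.

By smooth base change, this applies to the constant sheaf on $Z$, to $Rj_*\mbQ_\ell$ and to $\Psi_Z$. The first two applications identify the restriction of $Rj_*\mbQ_\ell$ to $\mbA^1\times\{0\}$ with the direct image of $\mbQ_\ell$ under $\mbG_m\to\mbA^1$. The third identifies $R\Gamma(V,\Psi_Z)$ with the stalk of this direct image at $0$. Thus $H^l(V;Z)$ has the asserted form for all $l$.

It remains to show that $H^l_T(V,\Psi_Z)=0$ for $l<c-\nu$. We use the perverse $t$-structure. The constant sheaf on $\mbG_m\times V$ lies in ${}^pD^{\geq\dim V+1}$. Restriction to the zero set of a function lowers this bound by at most one \cite[4.1.10]{BBD}, and $Rj_*$ is left $t$-exact. Applying this to the $\nu$ equations and then to $s$, we get $\Psi_Z\in{}^pD^{\geq\dim V-\nu}$. The $!$-restriction to $T$ is left $t$-exact, and $R\Gamma(T,-)$ lowers the bound by at most $\dim T$ \cite[4.2.4]{BBD}. This gives the required vanishing.
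\end{proof}

\subsection{Divisibility of Frobenius eigenvalues}

A constructible $\mbQ_\ell$-complex is \textit{integral} if the eigenvalues on its cohomology stalks at closed points are algebraic integers. By Deligne's integrality theorem, in the form given in \cite[\S4]{Illusie}, integral complexes are stable under $f^*$ and $Rf_*$. By the localization triangle, they are also stable under $\iota^!$ for a closed immersion $\iota$. In particular, $\Psi_Z$ is integral. We say that an eigenvalue is \textit{divisible by $p$} if it is $p$ times an algebraic integer.

\begin{Lemma}\label{lem:divisible}
Let $\mcK$ be an integral complex on a scheme $S$, and let $D\subset S\times\mbA^1$ be a closed subset which is quasi-finite over $S$. Then all eigenvalues on $H^*_D(S\times\mbA^1,\pr^*\mcK)$ are divisible by $p$.
\end{Lemma}

\begin{proof}
Let $\iota\colon S'\to S$ be a closed immersion with complement $S''$. Since $\pr$ is smooth, $\pr^*$ commutes with $\iota^!$. Hence our groups sit in a long exact sequence with the corresponding groups for $(S',\iota^!\mcK)$ and $(S'',\mcK|_{S''})$. By noetherian induction, it suffices to treat some non-empty open subset of $S$.

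We may thus assume that $S$ is smooth and irreducible, and that $\mcK$ has lisse cohomology sheaves. Give $D$ its reduced structure. Since $\dim D\leq\dim S$, the singular locus of $D$ and its components of dimension less than $\dim S$ do not dominate $S$. After shrinking $S$, we may assume that $D$ is empty or a divisor which is smooth over $\mbF_p$. By purity,
\[
H^l_D(S\times\mbA^1,\pr^*\mcK)\simeq H^{l-2}(D,\pr^*\mcK)(-1),
\]
and the assertion follows from integrality.
\end{proof}

\section{A Chevalley--Warning theorem for Witt vectors}\label{sec:CW}

In this section, we prove Theorem \ref{intro:CW}. We first compute a trace of Frobenius modulo $p$, and we then extract a valuation from its non-vanishing.

\subsection{The scheme of solutions and its space of curves}

\begin{Situation}\label{sit:CW}
Let $g_1,\dots,g_r$ be forms over $\mbZ_p[s]$ in $n$ variables, of degrees $d_j\geq1$. Let $e,m,N_1,\dots,N_r$ be positive integers such that
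\begin{equation}\label{eq:count}
nm>\sum_jd_jN_j.
\end{equation}
For a perfect $\mbF_p[s]$-algebra $A$, we view $W(A)$ as a $\mbZ_p[s]$-algebra through $s\mapsto[s]$. Fix $N\geq\max(m,N_1,\dots,N_r)$, and put $\omega(a)=e\max(m-a,0)$. Let $V$ be the affine space over $\mbF_p$ with coordinates $y_{i,a}$, where $1\leq i\leq n$ and $0\leq a<N$. For $y\in V(A)$, we define $x(y)\in W(A)^n$ by
\[
x(y)_i=\sum_{0\leq a<N}[s^{\omega(a)}y_{i,a}]\,p^a .
\]
Let $T\subset V$ be the subspace on which $y_{i,a}=0$ for all $i$ and all $a<m$. It has codimension $nm$. Let $Y\subset\mbG_m\times V$ be the closed subset defined by
\[
g_j(x(y))\equiv0\bmod p^{N_j}\qquad(1\leq j\leq r).
\]
\end{Situation}

Here a congruence modulo $p^{N_j}$ means the vanishing of $N_j$ Teichm\"uller digits. These digits lie in the perfection of $\mbF_p[s,y]$, and suitable $p$-power multiples of their exponents turn them into polynomials with the same zeros. We give $Y$ its reduced structure.

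\begin{Construction}\label{con:curves}
Let $M\geq2$, and let $\lambda$ be a variable. We define $\Sigma\subset\mbG_m\times V^M$ to be the closed subset of points $(s,y^{(0)},\dots,y^{(M-1)})$ such that
\[
g_j\Big(\sum_{\mu<M}x(y^{(\mu)})\lambda^\mu\Big)\equiv0\bmod p^{N_j}\qquad(1\leq j\leq r)
\]
as polynomials in $\lambda$. The $j$-th polynomial has at most $d_jM$ coefficients. Hence $\Sigma$ is the zero set of $M\sum_jd_jN_j$ functions. It contains the zero section, and it is stable under scalars because $x(cy)=[c]x(y)$.
\end{Construction}

\begin{Lemma}\label{lem:ev}
There is a morphism of perfections over the $s$-line
\[
\ev\colon\mbA^1\times V^M\times\mbA^1\to\mbA^1\times V,\qquad(s,(y^{(\mu)}),\alpha)\mapsto(s,z),
\]
such that $x(z)\equiv\sum_\mu x(y^{(\mu)})[\alpha]^\mu\bmod p^N$. On the fiber $s=0$, it satisfies
\begin{equation}\label{eq:linear}
z_{i,a}=\sum_\mu y^{(\mu)}_{i,a}\alpha^\mu\qquad\text{for }a<m.
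\end{equation}
\end{Lemma}

\begin{proof}
The $a$-th Teichm\"uller digit of $\sum_b[x_b]p^b+\sum_b[x'_b]p^b$ has the form $x_a+x'_a+C_a$. Here $C_0=0$, and $C_a$ is a polynomial in $p$-power roots of the $x_b,x'_b$ with $b<a$, homogeneous of degree one. Substitute $x_b=s^{\omega(b)}y_b$ and $x'_b=s^{\omega(b)}y'_b$. Since $\omega$ is non-increasing, $C_a$ becomes divisible by $s^{\omega(a-1)}$, hence by $s^{\omega(a)}$. So addition of Witt vectors is given by a morphism of perfections in the coordinates $(s,y)$. For $0<a<m$ we have $\omega(a-1)>\omega(a)$, so that $s^{-\omega(a)}C_a$ vanishes at $s=0$. The lemma follows, because $x(y)[\alpha]^\mu=x(\alpha^\mu y)$.
\end{proof}

\begin{Proposition}\label{prop:trace}
The alternating trace of Frobenius on $H^*(V\setminus T;Y)$ is congruent to $1$ modulo $p$ in the ring of algebraic integers. In particular, it is non-zero.
\end{Proposition}

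\begin{proof}
Choose $M\geq2$ so large that $H^l(V\setminus T;Y)=0$ for $l\geq M-1$. Put $S=V^M\setminus T^M$. By \eqref{eq:count}, the codimension of $T^M$ exceeds the number of equations of $\Sigma$ by at least $M$. Hence Lemma \ref{lem:cone} computes $H^l(S;\Sigma)$ for $l<M-1$. By smooth base change and homotopy invariance, we have $\Psi_{\Sigma\times\mbA^1}=\pr^*\Psi_\Sigma$ and $H^l(S\times\mbA^1;\Sigma\times\mbA^1)=H^l(S;\Sigma)$.

Let $U\subset S\times\mbA^1$ be the preimage of $V\setminus T$ under the fiber of $\ev$ at $s=0$, and let $D$ be its complement. At any point of $S$, one of the polynomials \eqref{eq:linear} in $\alpha$ is non-zero. Thus $D$ is quasi-finite over $S$. Consider the exact sequence
\[
H^l_D(S\times\mbA^1,\pr^*\Psi_\Sigma)\to H^l(S;\Sigma)\to H^l(U;\Sigma\times\mbA^1)\to H^{l+1}_D(S\times\mbA^1,\pr^*\Psi_\Sigma).
\]
By Lemma \ref{lem:divisible}, the eigenvalues on the outer terms are divisible by $p$. It follows that the unit class in $H^0(U;\Sigma\times\mbA^1)$ is non-zero. It also follows that, apart from the eigenvalue $1$ of this class, all eigenvalues on $H^l(U;\Sigma\times\mbA^1)$ for $l<M-1$ are divisible by $p$, counted with multiplicity.

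Now $\ev$ is a morphism of triples
\[
(\mbA^1\times V^M\times\mbA^1,\ \Sigma\times\mbA^1,\ U)\to(\mbA^1\times V,\ Y,\ V\setminus T).
\]
The constant curves give a section $(s,y)\mapsto(s,(y,0,\dots,0),0)$, which is again a morphism of triples. Hence $\ev^*$ is injective. Moreover, the unit class of $H^0(V\setminus T;Y)$ is non-zero, since its image is. So $H^*(V\setminus T;Y)$ has the eigenvalue $1$ once, in degree zero, and all its other eigenvalues are divisible by $p$.
\end{proof}

\subsection{Existence of solutions}

\begin{Theorem}\label{thm:CW}
In Situation \ref{sit:CW}, there exist a complete perfect real-valued field $F\supset\mbF_p(s)$ with $v(s)=1$ and a vector $x\in W(\mcO_F)^n$ with the following properties:
\begin{enumerate}
\item $v_e(x)=em$, and $g_j(x)\in p^{N_j}W(\mcO_F)$ for all $j$.
\item The residue field of $F$ carries a valuation with residue field $\mbF_p$.
\end{enumerate}
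\end{Theorem}

\begin{proof}
\textit{Step 1.} Let $\overline Y$ be the closure of $Y$ in $\mbP^1\times\mbP^{nN}$. The complement of $Y$ is the support of an effective Cartier divisor. For an admissible blow-up $Y'\to\overline Y$, let $j'\colon Y\to Y'$ be the inclusion. Let $O'\subset Y'$ be the preimage of $\{0\}\times(V\setminus T)$, and let $\overline{O'}$ be its closure. Proper base change gives
\[
H^*(V\setminus T;Y)=H^*(O',(Rj'_*\mbQ_\ell)|_{O'}).
\]
The right-hand side is the cohomology of a constructible complex on the projective scheme $\overline{O'}$, namely of the direct image from $O'$. By Proposition \ref{prop:trace} and the Grothendieck trace formula, the finite set $\overline{O'}(\mbF_p)$ is non-empty.

These sets form a cofiltered system, so their limit is non-empty. Lemma \ref{lem:RZ} gives a valuation ring $\mcO$ with residue field $\mbF_p$ and a point $(s,y)\in Y(\Frac\mcO)$ whose center on every $Y'$ lies in $\overline{O'}$. Let $w$ be the valuation of $\mcO$.

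\textit{Step 2.} We claim that, for all integers $b\geq1$,
\begin{equation}\label{eq:ineq}
w(s)>0,\qquad w(s)+b\,w(y_{i,a})>0\ \text{ for all }i,a,\qquad w(s)>b\min_{i,\,a<m}w(y_{i,a}).
\end{equation}
Let $(\phi_0,\dots,\phi_h)$ be one of the tuples $(s,1)$, $(sy_{i,a}^b,1)$ or $(s,(y_{i,a}^b)_{i,\,a<m})$. It defines a morphism $Y\to\mbP^h$, which extends to some $Y'$. In a neighborhood of $O'$ the functions $\phi_l$ are regular without common zero, and $\phi_0$ vanishes on $O'$. So $O'$, and hence $\overline{O'}$, maps into the hyperplane where the zeroth coordinate vanishes. This means that $w(\phi_0)>\min_{l\geq1}w(\phi_l)$, which is the claim.

\textit{Step 3.} Consider the prime ideals $\mathfrak q=\sqrt{s\mcO}$ and $\mathfrak q'=\bigcap_bs^b\mcO$. Then $\mcO_1=(\mcO/\mathfrak q')_{\mathfrak q}$ is a valuation ring of rank one, in which $s$ is a non-zero element of the maximal ideal. By \eqref{eq:ineq}, all $y_{i,a}$ lie in $\mcO_{\mathfrak q}$, and one of them with $a<m$ is a unit.

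Let $F$ be the completion of the perfection of $\Frac\mcO_1$, normalized by $v(s)=1$, and put $x=x(y)\in W(\mcO_F)^n$. The equations of $Y$ hold in $\mcO_{\mathfrak q}$, hence in $\mcO_F$. Since $\omega(a)+ea=e\max(m,a)$, we have $v_e(x)=em$. This proves (1). The residue field of $F$ is the perfection of $\Frac(\mcO/\mathfrak q)$, and $\mcO/\mathfrak q$ is a valuation ring with residue field $\mbF_p$. This proves (2).
\end{proof}

\section{The Tsen--Lang theorem for degenerations}\label{sec:deg}

In this section, we combine Theorem \ref{thm:CW} with Tsen's argument to produce approximate zeros, and we deduce Theorem \ref{intro:main}.

\subsection{Approximate zeros}

\begin{Proposition}\label{prop:approx}
Let $R$ be a complete discrete valuation ring of characteristic zero, with fraction field $K$ and normalized valuation $v$. Assume that its residue field $k$ is finitely generated of transcendence degree $a\geq1$ over $\mbF_p$. Let $f$ be a system of level $a+1$ with coefficients in $R$, and let $C\geq1$ be an integer. Then there exist a valued extension $K'$ of $K$ and a vector $z\in K'^n$ such that:
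\begin{enumerate}
\item $v(z)=0$, and $v(f_j(z))\geq C$ for all $j$.
\item The residue field of $K'$ carries a valuation which is trivial on $k$ and has residue field $k$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\textit{Step 1.} Let $e=v(p)$, let $s$ be a uniformizer, and put $u=p/s^e$. If $\bar u$ is algebraic over $\mbF_p$, we multiply $s$ by a unit with transcendental residue. We may thus assume that $\bar u$ is transcendental. For $c_l\in\mbZ_p$, it follows that
\begin{equation}\label{eq:monomial}
v\Big(\sum_lc_ls^l\Big)=\min_l\,(e\,v_p(c_l)+l),
\end{equation}
since terms of equal valuation contribute distinct powers of $\bar u$. The closure $E$ of $\mbQ_p(s)$ in $K$ has uniformizer $s$ and residue field $\mbF_p(\bar u)$.

Let $b=(b_1,\dots,b_{a-1})$ in $R$ lift a transcendence basis of $k$ over $\mbF_p(\bar u)$, and let $A=\mbZ_p[s,u,b]\subset R$. Then $A/sA$ is the polynomial ring $\mbF_p[\bar u,\bar b]$. The closure $R_1\subset R$ of $A_{(s)}$ is a complete discrete valuation ring with uniformizer $s$. Let $\theta_1,\dots,\theta_\delta\in R$ lift a basis of $k$ over $\mbF_p(\bar u,\bar b)$. They form a basis of $R$ over $R_1$.

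\textit{Step 2.} For vectors $X_1,\dots,X_\delta$ of $n$ variables each, write
\[
f_j\Big(\sum_lX_l\theta_l\Big)=\sum_lf_{j,l}(X_1,\dots,X_\delta)\,\theta_l,
\]
where the $f_{j,l}$ are forms over $R_1$. There exist $c\in A\setminus sA$ and forms $f'_{j,l}$ over $A$ such that $cf_{j,l}\equiv f'_{j,l}\bmod s^C$. Write the coefficients of the $f'_{j,l}$ as polynomials in $u,b$ over $\mbZ_p[s]$, of degree at most $h$ in each of these variables.

For an integer $B\geq1$, substitute $X_l=\sum_\beta X_{l,\beta}b^\beta$, where $\beta$ runs over the integer vectors in $[0,B)^{a-1}$. We obtain
\[
f'_{j,l}=\sum_{\gamma\in[0,\,d_jB+h)^{a-1}}H_{j,l,\gamma}\,b^\gamma,
\]
where $H_{j,l,\gamma}$ is a form of degree $d_j$ over $\mbZ_p[s,u]$ in $n'=n\delta B^{a-1}$ variables. Since $n>\sum d_j^{a+1}$, we can choose $B$ such that
\[
n'>\delta\sum_jd_j^2(d_jB+h)^{a-1}.
\]
In other words, the system $H$ has level $2$.

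\textit{Step 3.} As $s^eu=p$, the forms $g_{j,l,\gamma}=s^{eh}H_{j,l,\gamma}$ have coefficients in $\mbZ_p[s]$. We assign to $g_{j,l,\gamma}$ the precision $d_jm+h+C$. Since $H$ has level $2$, the inequality \eqref{eq:count} holds for large $m$. Let $F$ and $x\in W(\mcO_F)^{n'}$ be given by Theorem \ref{thm:CW}, and let $\kappa$ be the residue field of $F$.

Put $L=L_{F,e}$. By Lemma \ref{lem:gauss}, the formula \eqref{eq:monomial} also holds in $L$. Thus $s\mapsto[s]$ defines an embedding $E\to L$ of valued fields. The vector $x'=x/[s]^{em}$ satisfies $v_e(x')=0$ and
\[
v_e(H_{j,l,\gamma}(x'))\geq e(d_jm+h+C)-eh-ed_jm\geq C.
\]

\textit{Step 4.} Apply Lemma \ref{lem:tensor} over $\mbF_p$ to the trivially valued field $k$ and to $\kappa$, with the valuation from Theorem \ref{thm:CW}(2). We see that $k\otimes_{\mbF_p}\kappa$ is a domain, and that its fraction field $k'$ has a valuation as required in (2). The ring $k\otimes_{\mbF_p(\bar u)}\kappa(\bar u)$ is a localization of this domain. Applying Lemma \ref{lem:tensor} again, we obtain a valued field $K'=\Frac(K\otimes_EL)$ with residue field $k'$.

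Let $z=\sum_{l,\beta}b^\beta\theta_l\otimes x'_{l,\beta}$. The residues of the $b^\beta\theta_l$ are linearly independent over $\mbF_p(\bar u)$, so $v(z)=0$. Finally,
\[
cf_j(z)\equiv\sum_{l,\gamma}H_{j,l,\gamma}(x')\,b^\gamma\theta_l\equiv0\bmod s^C,
\]
and $c$ is a unit. This proves (1).
\end{proof}

\subsection{Rational points on special fibers}

\begin{Lemma}\label{lem:fg}
Let $i\geq2$. Let $R$ be a regular local ring of characteristic zero whose residue field $k$ is finitely generated of transcendence degree $a\leq i-1$ over $\mbF_p$. Let $\mcX$ be a proper $R$-scheme whose generic fiber has level $i$. Then $\mcX(k)\neq\emptyset$.
\end{Lemma}

\begin{proof}
Choose a system $f$ of level $i$ over $R$ and a morphism $Z(f)\to\mcX$ over $R[1/c]$, where $c\neq0$. Suppose that $\dim R\geq2$, and let $t_1,t_2$ be part of a regular system of parameters. The elements $t_2-t_1^b$ for $b\geq2$ generate distinct primes of height one, so one of these primes does not contain $pc$. The quotient by it satisfies the same hypotheses and has the same residue field. By induction, we may assume that $R$ is a discrete valuation ring.

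If $a=0$, we replace $R$ by the localization of $R[t]$ at the generic point of its special fiber. This is harmless, since a proper $k$-scheme with a $k(t)$-point has a $k$-point. We may therefore assume that $a\geq1$, and also that $R$ is complete.

For each $C$, let $K'_C$ and $z_C$ be as in Proposition \ref{prop:approx}, and let $k'_C$ be the residue field of $K'_C$. Let $R^*$ be a non-principal ultraproduct of the valuation rings of the $K'_C$, and put $R'=R^*/\bigcap_bp^bR^*$. This is a valuation ring dominating $R$, and its residue field is the ultraproduct of the $k'_C$. The vectors $z_C$ define a zero of $f$ in $R'^n$ with a unit entry. We obtain a point of $\mcX(\Frac R')$, which extends to $R'$ by properness. By \L o\'s's theorem, $\mcX(k'_C)\neq\emptyset$ for some $C$. Proposition \ref{prop:approx}(2) and properness now give a $k$-point.
\end{proof}

\begin{Theorem}\label{thm:main}
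Let $k$ be a field in $\mcT_i$.
\begin{enumerate}
\item Let $B$ be a regular integral scheme, flat and of finite type over $\mbZ$. Let $\mcX\to B$ be a proper morphism whose generic fiber has level $i$. Then $\mcX(k)\to B(k)$ is surjective.
\item Let $R$ be a regular local ring of characteristic zero, with an embedding of its residue field into $k$. Let $\mcX$ be a proper $R$-scheme whose generic fiber has level $i$. Then the special fiber of $\mcX$ has a $k$-point.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) For fixed $\mcX\to B$, the assertion is a first-order sentence about $k$. So it suffices to treat the two kinds of fields in the definition of $\mcT_i$. If $k$ has transcendence degree at most $i-1$, we apply Lemma \ref{lem:fg} to the local rings of $B$.

In the other case, we may assume that $k$ is finite over $\mbF_p(x_1,\dots,x_{i-2})((t))$. Then $k\simeq k_1((t_1))$, where $k_1$ has transcendence degree $i-2$. Let $k^h\subset k$ be the henselization of $k_1(t_1)$. By the first case, the image of $\mcX(k)$ contains $B(k^h)$. This subset is dense in $B(k)$ by Greenberg's approximation theorem \cite{Greenberg}. On the other hand, a proper morphism over a complete valued field has closed image on rational points \cite[Theorem 1.3]{MB}. Hence the image is all of $B(k)$.

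(2) By Popescu \cite{Popescu}, $R$ is a filtered colimit of regular local rings essentially of finite type over $\mbZ$. The scheme $\mcX$, the system $f$ and a morphism $Z(f)\to\mcX$ over some $R[1/c]$ descend to one of these rings. They then spread out over a scheme $B$ as in (1), since the regular locus of a scheme of finite type over $\mbZ$ is open. We apply (1) to the point $\Spec k\to\Spec R\to B$.
\end{proof}

\subsection{Close local fields}

A $p$-adic field $K$ with residue field $\mbF_q$, uniformizer $\pi$ and ramification index $e$ satisfies $\mcO_K/\pi^e\simeq\mbF_q[t]/t^e$. It is thus close to $\mbF_q((t))$ in the sense of Krasner and Deligne \cite{Deligne}.

\begin{Corollary}\label{cor:close}
Let $\mcX\to B$ be as in Theorem \ref{thm:main}(1) with $i=2$, and fix $q$ and $m\geq1$. There exists $e_0$ with the following property. For every $p$-adic field $K$ with residue field $\mbF_q$ and ramification index at least $e_0$, the reduction modulo $\pi^m$ of any point of $B(\mcO_K)$ lifts to $\mcX(\mcO_K/\pi^m)$.
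\end{Corollary}

\begin{proof}
Otherwise there are counterexamples $b_\nu\in B(\mcO_{K_\nu})$ whose ramification indices tend to infinity. The sets $B(\mbF_q[t]/t^l)$ are finite. After passing to a subsequence, the image of $b_\nu$ in each of them is eventually constant. These images define a point $b\in B(\mbF_q[[t]])$. By Theorem \ref{thm:main}(1) and properness, $b$ lifts to $\mcX(\mbF_q[[t]])$. Reducing this lift modulo $t^m$ gives a contradiction.
\end{proof}

\section{Forms over tame fields}\label{sec:tame}

In this last section, we turn points on special fibers into zeros of forms over tame fields of mixed characteristic.

\subsection{Recollections on tame fields}

We use the following results of Kuhlmann \cite[Theorem 1.4 and \S3]{Kuhlmann}; for (K4), see also \cite[\S2.1]{Kartas}.
\begin{enumerate}
\item[(K1)] Let $K\subset K'$ be tame fields. If the value group and the residue field of $K$ are existentially closed in (resp.\ elementary substructures of) those of $K'$, then the same holds for $K$ in $K'$. Two tame fields of characteristic $p$ with elementarily equivalent value groups and residue fields are elementarily equivalent.
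\item[(K2)] Let $K_1$ be relatively algebraically closed in a tame field $K$, and assume that the residue field extension is algebraic. Then $K_1$ is tame, the residue fields agree, and the quotient of the value groups is torsion-free.
\item[(K3)] A coarsening of a tame valuation is tame, and so is the valuation induced on its residue field.
\item[(K4)] Let $K$ be a valued field with value group $\Gamma$ and residue field $k$ of characteristic $p$. Let $\Gamma'$ be a $p$-divisible group between $\Gamma$ and $\Gamma\otimes\mbQ$. Then $K$ has an algebraic extension which is tame, with value group $\Gamma'$ and with residue field the perfection of $k$.
\end{enumerate}

\subsection{The transfer principle}

\begin{Theorem}\label{thm:transfer}
Let $K$ be a tame field of characteristic zero with divisible value group, whose residue field $k$ belongs to $\mcT_i$. Then $K$ is $T_i$.
\end{Theorem}

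\begin{proof}
Let $K_0\subset K$ be generated over $\mbQ$ by lifts of a transcendence basis of $k$ over $\mbF_p$. Its valuation is a Gauss extension of the $p$-adic one, so it is discrete. By (K2), the relative algebraic closure of $K_0$ in $K$ is tame, with residue field $k$ and value group $\mbQ$. By (K1), it is an elementary subfield. Since $T_i$ is expressed by first-order sentences, we may assume that $K$ is algebraic over $K_0$. Then $\mcO_K$ has rank one and is a filtered union of discrete valuation rings $R_\alpha$.

Let $f$ be a system of level $i$ over $K$. Let $S\subset\mbP^{n-1}_{\mcO_K}$ be the schematic closure of $Z(f)$, with the Cartier divisor defined by $p$. Schematic closures and blow-ups commute with flat base change. Hence every admissible blow-up $S'$ of $S$ comes from a proper scheme over some $R_\alpha$ with generic fiber $Z(f)$. By Theorem \ref{thm:main}(2), the special fiber of $S'$ has a $k$-point.

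By the compactness theorem, these special fibers have a compatible system of points over some elementary extension $k^*$ of $k$. Lemma \ref{lem:RZ} then gives a valued extension $K'$ of $K$ with $Z(f)(K')\neq\emptyset$, whose residue field embeds into $k^*$ over $k$. As $k^*$ is perfect, we may assume by (K4) that $K'$ is tame. The field $k$ is existentially closed in the residue field of $K'$, and $\mbQ$ is existentially closed in every ordered abelian group containing it. By (K1), we conclude that $Z(f)(K)\neq\emptyset$.
\end{proof}

\begin{Theorem}\label{thm:rankone}
Let $K$ be a tame field of characteristic zero with value group $\Gamma\subset\mbR$ and residue field $k$ of transcendence degree $a$ over $\mbF_p$. For a prime $\ell$, let $r_\ell=\dim_{\mbF_\ell}\Gamma/\ell\Gamma$, and put $\rho=\sup_\ell r_\ell$. Assume that $1\leq a+\rho<\infty$. Then $K$ is $T_{a+\rho+1}$. If $k$ is the perfection of $\mbF_p(x_1,\dots,x_a)$, then $K$ is not $C_{a+\rho}$.
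\end{Theorem}

\begin{proof}
For $\rho=0$, the first assertion is Theorem \ref{thm:transfer}. Let $\rho\geq1$, and let $K^*$ be an $\aleph_1$-saturated elementary extension of $K$, with value group $\Gamma^*$. Let $\Delta\subset\Gamma^*$ be the largest convex subgroup not containing $v(p)$. Since $\Gamma$ is $p$-divisible, $b\Gamma$ is dense in $\mbR$ for every $b\geq1$. It follows that $\Delta\neq0$ and that $b\Gamma^*$ is dense in $\Gamma^*$. Hence $\Gamma^*/\Delta$ is divisible, and $\Delta$ is a dense regular ordered group with $\dim\Delta/\ell\Delta=r_\ell$ for all $\ell$.

By (K3), the coarsening of $K^*$ by $\Delta$ is tame. Its residue field $k_\Delta$ is a tame field of characteristic $p$, with value group $\Delta$ and residue field elementarily equivalent to $k$. We claim that $k_\Delta$ belongs to $\mcT_{a+\rho+1}$.

Choose $\mbQ$-linearly independent real numbers $\tau_1,\dots,\tau_\rho$, and let
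\[
\Gamma'=\bigoplus_{j=1}^{\rho}\mbZ[\,1/\ell: r_\ell<j\,]\cdot\tau_j\subset\mbR.
\]
This group is $p$-divisible, and $\dim\Gamma'/\ell\Gamma'=r_\ell$. Dense regular ordered groups with the same such invariants are elementarily equivalent \cite{RZ}, so $\Gamma'$ is elementarily equivalent to $\Delta$. Give $k(t_1,\dots,t_\rho)$ the valuation which is trivial on $k$ and satisfies $v(t_j)=\tau_j$. By (K4), it has a tame algebraic extension with value group $\Gamma'$ and residue field $k$. This extension has transcendence degree $a+\rho$ over $\mbF_p$, and it is elementarily equivalent to $k_\Delta$ by (K1). This proves the claim. Theorem \ref{thm:transfer} now shows that $K^*$, and hence $K$, is $T_{a+\rho+1}$.

For the last assertion, choose $\ell\neq p$ with $r_\ell=\rho$. The field $k$ has a valuation with value group $\mbZ[1/p]^a$ and residue field $\mbF_p$. Composing with it, we get a valuation on $K$ with residue field $\mbF_p$, whose value group has $\ell^{a+\rho}$ classes modulo $\ell$. Let $c_\gamma\in K^\times$ represent these classes, and let $\mathrm N$ be a lift to $\mbZ$ of the norm form of $\mbF_{p^\ell}/\mbF_p$. The non-zero terms of $\sum_\gamma c_\gamma\mathrm N(X_\gamma)$ always have distinct valuations. So this form of degree $\ell$ in $\ell^{a+\rho+1}$ variables has no non-trivial zero.
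\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Deligne} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem{Esnault03} H.~Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. 151 (2003).

\bibitem{Esnault06} H.~Esnault, \emph{Deligne's integrality theorem in unequal characteristic and rational points over finite fields}, Ann. of Math. 164 (2006).

\bibitem{EX} H.~Esnault and C.~Xu, \emph{Congruence for rational points over finite fields and coniveau over local fields}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{FR} N.~Fakhruddin and C.~S.~Rajan, \emph{Congruences for rational points on varieties over finite fields}, Math. Ann. 333 (2005).

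\bibitem{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem{Gaitsgory} D.~Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).

\bibitem{GK} F.~Gambardella and K.~Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.

\bibitem{Greenberg} M.~J.~Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).

\bibitem{Illusie} L.~Illusie, \emph{Miscellany on traces in $\ell$-adic cohomology: a survey}, Jpn. J. Math. 1 (2006).

\bibitem{JK} F.~Jahnke and K.~Kartas, \emph{Beyond the Fontaine--Wintenberger theorem}, arXiv:2304.05881.

\bibitem{KartasC1} K.~Kartas, \emph{On geometrically $C_1$ fields}, preprint, 2024.

\bibitem{Kartas} K.~Kartas, \emph{Perfectoid $C_i$ transfer}, arXiv:2504.14719.

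\bibitem{Kuhlmann} F.-V.~Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. Reine Angew. Math. 719 (2016).

\bibitem{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).

\bibitem{MB} L.~Moret-Bailly, \emph{An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. 139 (2012).

\bibitem{Popescu} D.~Popescu, \emph{On a question of Swan}, with an appendix by K.~\v{C}esnavi\v{c}ius, Algebr. Geom. 6 (2019).

\bibitem{RZ} A.~Robinson and E.~Zakon, \emph{Elementary properties of ordered abelian groups}, Trans. Amer. Math. Soc. 96 (1960).

\bibitem{Stacks} The Stacks project authors, \emph{The Stacks project}.

\bibitem{Starr} J.~Starr, \emph{Rationally simply connected varieties and pseudo algebraically closed fields}, preprint, 2017.

\bibitem{SX} J.~Starr and C.~Xu, \emph{Rational points of rationally simply connected varieties over global function fields}, Ann. H. Lebesgue 3 (2020).

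\bibitem{Temkin} M.~Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. 185 (2011).

\bibitem{Tsen} C.~Tsen, \emph{Zur Stufentheorie der quasi-algebraisch-Abgeschlossenheit kommutativer K\"orper}, J. Chinese Math. Soc. 1 (1936).

\bibitem{Verdier} J.-L.~Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

\end{thebibliography}
\end{document}
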